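# Generic spectral simplicity for convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hillairet and Judge proved that almost every triangle has simple Dirichlet spectrum. We prove that every bounded convex planar domain, stretched in any given direction, has simple Dirichlet spectrum and simple Neumann spectrum for all but countably many stretch factors. In every dimension, we prove generic Dirichlet and Neumann simplicity for simplices and ellipsoids. We also prove generic Dirichlet simplicity among the linear images of any smooth convex body and among the projective images of any convex polytope.

## 1. Introduction

Domains are bounded, open and connected, and functions are real. A spectrum is *simple* if every eigenspace is one-dimensional.

### Previous results

Simplicity is generic in the infinite-dimensional space of smooth domains [U]. For finite-dimensional families, the best results I know are due to Hillairet and Judge.

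* Almost every simply connected polygon with at least four vertices has simple Dirichlet and simple Neumann spectrum [HJ1]. Here all vertices move independently.
* Almost every triangle has simple Dirichlet spectrum. This is the main theorem of [HJ2]. That paper also treats simplices, stacked polytopes, and stretched domains with a smooth, strictly increasing profile. It allows mixed boundary conditions on simplices but explicitly excludes the Neumann condition.
* Ellipses have simple Dirichlet and simple Neumann spectrum outside a countable set of eccentricities, and the generic ellipsoid in $\mathbb R^3$ has simple spectrum [HJ3]. The proof for ellipses uses their symmetry and the explicit spectrum of the disc.

### New results

Given orthonormal coordinates $(x,y)$, write $\Omega_t=\{(x/t,y):(x,y)\in\Omega\}$.

**Theorem A.** *Let $\Omega\subset\mathbb R^2$ be any convex domain. For all but countably many $t>0$, the Dirichlet spectrum and the Neumann spectrum of $\Omega_t$ are each simple. The same holds for almost every linear image of $\Omega$.*

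No smoothness, symmetry or strict convexity is assumed. The main theorem of [HJ2] is the Dirichlet case with $\Omega$ a triangle. Theorem A follows from the case $Y=(0,1)$ of the next result, together with Lemma 1(b).

**Theorem B.** *Let $Y\subset\mathbb R^n$ be a convex domain with simple Dirichlet (respectively Neumann) spectrum. Let*
$$\Omega=\{(x,y): x\in I,\ y\in c(x)+L(x)Y\}\subset\mathbb R^{1+n}$$
*be a convex domain, where $I$ is an open interval, $c:I\to\mathbb R^n$ and $L>0$. Then $\Omega_t$ has simple Dirichlet (respectively Neumann) spectrum for all but countably many $t>0$.*

**Corollary.** *In every dimension, almost every simplex and almost every ellipsoid has simple Dirichlet spectrum and simple Neumann spectrum.*

This follows by induction on the dimension, using $\{0<x<1,\ y\in xY\}$, $\{|x|<1,\ y\in\sqrt{1-x^2}\,Y\}$ and Lemma 1(b). It settles the Neumann case excluded in [HJ2].

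**Theorem C.** *Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a convex domain whose boundary is $C^{2,\gamma}$, $0<\gamma\le1$, near the two endpoints of some diameter. Then almost every linear image of $\Omega$ has simple Dirichlet spectrum.*

A projective map is *admissible* for $\Omega$ if it sends no point of $\overline\Omega$ to infinity.

**Theorem D.** *For every convex $d$-polytope, almost every admissible projective image has simple Dirichlet spectrum. Consequently, for every $N\ge d+1$, the convex hull of almost every $N$-tuple in $\mathbb R^d$ has simple Dirichlet spectrum.*

We do not exhibit an explicit triangle with simple spectrum. We also leave open the analogue of Theorem A for arbitrary convex bodies in dimension at least three.

The strategy of following an analytic eigenvalue branch as $t\to0$, expanding in transverse modes, and using the integrability of the derivative of the branch comes from [HJ2]. We replace the comparison with a separable operator and the Airy analysis by a first-order system, monotone quantities and a Wronskian. For Theorem B these need only one derivative of the boundary.

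## 2. Analytic branches

Consider the images of a convex domain under a real-analytic one-parameter family of affine or admissible projective maps. After unitary pull-back, their Laplacians form a self-adjoint holomorphic family of type (B) with compact resolvent. By Kato–Rellich theory [K, Ch. VII, Theorem 3.9 and Remark 4.22], there is an orthonormal basis of eigenfunctions that, together with its eigenvalues, is real-analytic on the whole parameter interval.

If two of these eigenvalue functions coincide identically, we call their common value a *double branch*.

**Lemma 1** (cf. [HJ1]).

(a) *If there is no double branch, the spectrum is simple for all but countably many parameters.*

(b) *If one linear (respectively admissible projective) image of a convex domain has simple spectrum, then almost every such image does.*

*Proof.* Two distinct analytic functions agree on an at most countable set, which gives (a).

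In (b), the maps form an open subset of a Euclidean space, with two components exchanged by a reflection. For projective maps, put $0\in\Omega$ and write them as $X\mapsto AX/(1+w\cdot X)+v$, where $w$ ranges over an open convex set. The set of parameters with simple spectrum is Borel. If a ball of parameters contains one such point, no segment in the ball through that point has a double branch. By (a) and polar coordinates, almost every point of the ball has simple spectrum. Chains of overlapping balls finish the proof. ∎

The Laplacian of $\Omega_t$ is unitarily equivalent to the operator on $L^2(\Omega)$ defined by
$$q_t(u)=\int_\Omega t^2|\nabla_xu|^2+|\nabla_yu|^2,$$
with form domain $H^1_0(\Omega)$ or $H^1(\Omega)$.

**In Sections 3–6 we assume that $q_t$ has a double branch $E(t)$ and derive a contradiction.** Let $\mathcal V_t$ be the span of the two corresponding orthonormal eigenfunctions $u^1,u^2$. The letter $u$ denotes an arbitrary unit vector of $\mathcal V_t$. Constants are independent of $u$ and of $t\in(0,1]$.

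Differentiating the eigenvalue equation gives
$$K:=t^2\|\nabla_xu\|^2=\tfrac12\,tE'(t).\tag{1}$$
Thus $E$ is nondecreasing and has a limit $E_0\ge0$ as $t\to0$. Put $\varepsilon=E-E_0\ge0$.

**Lemma 2.** *Suppose that $e(t)>0$, that $e(t)\to0$ as $t\to0$, and that $te'\ge r\,e\,(1-Ce^\theta)$ for small $t$, where $r,\theta>0$. Then $e=O(t^r)$.*

*Proof.* For small $t$ we have $te'\ge re/2$, so $e=O(t^{r/2})$. Hence $(\log(e/t^r))'\ge-Ct^{r\theta/2-1}$, which is integrable at $0$. ∎

## 3. A first-order system

We begin the proof of Theorem B. Write $I=(\alpha,\beta)$ and rescale $Y$ so that $\sup L=1$.

### Geometry

Let $(l_i,r_i)$ be the projection of $Y$ onto the $i$th axis. The functions $c_i+r_iL$ and $-c_i-l_iL$ are concave, and their sum is $(r_i-l_i)L$. Hence $L$ is concave, $c$ is locally Lipschitz, and increments of $c'$ are bounded by a constant times the corresponding increments of $L'$.

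Extend $L$ continuously to $\bar I$ and set
$$\rho=1+|L'|,\qquad \tau(x)=\operatorname{dist}(x,\partial I),\qquad M=\{x\in\bar I:L(x)=1\}.$$
Concavity gives $|L'|\le L/\tau$ and $L\ge\tau/|I|$. Therefore
$$|c'|\le C\rho,\qquad \rho/L\le C/\tau.\tag{2}$$

The set $M$ is a point or a closed interval, and $c$ is affine on its interior. Fix $\delta>0$ smaller than the distance from $M$ to any endpoint of $I$ that is not in $M$, and put
$$J=\{x\in I:\operatorname{dist}(x,M)<\delta\}.$$
Then $\rho/L$ is bounded on $J$. This remains true when $M$ contains an endpoint of $I$, because $|L'|$ decreases towards $M$.

### Transverse modes

For $z\in Y$ define
$$U(x,z)=L^{n/2}u(x,c+Lz),\qquad P(x,z)=tL^{n/2}(\partial_xu)(x,c+Lz).$$
Regard these as functions of $x$ with values in $L^2(Y)$, whose inner product is denoted $\langle\cdot,\cdot\rangle$. Their squared norms in $L^2(I\times Y)$ are $1$ and $K$. The change of variables is locally bi-Lipschitz, and the chain rule gives
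$$tU'=P+tBU,\qquad B=L^{-1}\Big[(c'+L'z)\cdot\nabla_z+\frac n2L'\Big].\tag{3}$$

Let $\phi_j$ be an orthonormal eigenbasis of $Y$ for the chosen boundary condition, with eigenvalues $\mu_j$. Put
$$a_j=\langle U,\phi_j\rangle,\qquad p_j=\langle P,\phi_j\rangle,\qquad V_j=\mu_j/L^2.$$
Then
$$\sum_j\int_IV_ja_j^2=\|\nabla_yu\|^2\le E.\tag{4}$$

Pair (3) with $\phi_j$. Also test the eigenvalue equation against the function whose transform is $\eta(x)\phi_j(z)$, with $\eta\in C_c^\infty(I)$. The result is
$$ta_j'=p_j+tf_j,\qquad tp_j'=(V_j-E)a_j+tg_j,\tag{5}$$
where $f_j=\langle BU,\phi_j\rangle$ and $g_j=-\langle P,B\phi_j\rangle$. In particular $a_j,p_j\in H^1_{\rm loc}(I)$. By (2) and (4), the following bounds hold in $L^2(I)$:
$$\|p_j\|\le\sqrt K,\qquad \|f_jL/\rho\|\le C,\qquad \|g_jL/\rho\|\le C_j\sqrt K.\tag{6}$$

Finally, let $\eta\in C^1(\bar I)$. Test the equation for $u^1$ against $\eta u^2$, test the equation for $u^2$ against $\eta u^1$, and subtract. This gives $\int_\Omega\eta'(u^1\partial_xu^2-u^2\partial_xu^1)=0$. Using superscripts $(1),(2)$ for the quantities attached to $u^1,u^2$, we obtain the flux identity
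$$\langle U^{(1)},P^{(2)}\rangle=\langle U^{(2)},P^{(1)}\rangle\quad\text{for a.e. }x\in I.\tag{7}$$

## 4. Proof of Theorem B when $E_0>0$

Put $\kappa=(\varepsilon+t^2)^{1/2}$. There is a sequence $t\to0$ along which
$$K\le2\kappa^2.\tag{8}$$
Otherwise (1) would give $t(\kappa^2)'\ge4\kappa^2$ for all small $t$, and hence $t^2\le\kappa^2=O(t^4)$. We work along this sequence throughout the section. In particular $K\to0$.

### 4.1. Concentration

**Lemma 3.** *There is a unique $k$ with $\mu_k=E_0$, and $\int_{O\cap I}a_k^2\to1$ for every neighbourhood $O$ of $M$.*

*Proof.* Given any subsequence and any choice of $u$, pass to a further subsequence along which each $a_j^2\,dx$ converges weakly to a measure $\nu_j$ on $\bar I$. Since $V_j\ge\mu_j\to\infty$, (4) implies $\sum_j\nu_j(\bar I)=1$.

Extend $V_j$ continuously to a map $\bar I\to[0,\infty]$. The $\mu_j$ are distinct and $V_j=\mu_j$ on $M$. It therefore suffices to prove that $\nu_j$ is supported in $M\cap\{V_j=E_0\}$.

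*Step 1: $\nu_j$ is supported in $\{V_j=E_0\}$.* In a Lipschitz domain, the integral of $|w|$ over the $r$-neighbourhood of the boundary is at most $Cr\|w\|_{W^{1,1}}$. Taking $w=|u|^2$ gives
$$\int_{\{\tau\le2t\}}a_j^2\le C(t+\sqrt K)\to0.$$

Let $\chi_t$ be the piecewise linear cutoff equal to $0$ for $\tau\le t$ and to $1$ for $\tau\ge2t$. On its support, $t\rho/L\le C$ by (2). For $\eta\in C^1(\bar I)$, (5) and (6) give $\|t(\eta\chi_ta_j)'\|\le C$, and so
$$\int\eta\chi_t(V_j-E)a_j^2=-\int p_j\,t(\eta\chi_ta_j)'-\int tg_j\,\eta\chi_ta_j=O(\sqrt K).$$
Now take $\eta\ge0$ supported where $V_j-E_0$ has one sign and is bounded away from zero. It follows that $\int\eta\,d\nu_j=0$.

*Step 2: there is no mass at turning points.* Suppose that $V_j(x^*)=E_0$ with $x^*\notin M$. By symmetry assume $x^*>\max M$. Since $E_0>0$, we have $\mu_j>0$ and $L(x^*)>0$. Moreover $x^*$ is the only such point to the right of $M$. We show that $\nu_j(\{x^*\})=0$.

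Choose a compact interval $S\subset\bar I\setminus M$ that is a relative neighbourhood of $x^*$ and on which $L>0$. On $S$ we have $V_j'\ge c_0\rho$ for some $c_0>0$. By Step 1, $(E-V_j)a_j\to0$ in $L^2(S)$. Thus
$$H=p_j^2+(E-V_j)a_j^2$$
tends to zero in $L^1(S)$. After passing to a subsequence, it also tends to zero almost everywhere. By (5),
$$H'=-V_j'a_j^2+R,\qquad R=2p_jg_j+2(E-V_j)a_jf_j,$$
and (6) gives $\|R/\rho\|_{L^1(S)}\to0$. Fix $x_1\in S$ with $x_1<x^*$ and $H(x_1)\to0$.

If $x^*<\beta$, also fix $x_2\in S\cap(x^*,\beta)$ with $H(x_2)\to0$. Since $\rho$ is bounded on $[x_1,x_2]$, integrating $H'$ gives $\int_{x_1}^{x_2}a_j^2\to0$.

If $x^*=\beta$, then $V_j\le E_0\le E$ on $S$, so $H\ge0$. The function $1/\rho$ is positive, nonincreasing and at most $1$ on $S\cap I$. The second mean value theorem therefore gives $\int_{x_1}^xH'/\rho\ge-H(x_1)$ for every $x\in(x_1,\beta)$. Hence
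$$c_0\int_{x_1}^\beta a_j^2\le H(x_1)+\|R/\rho\|_{L^1(S)}\to0.\qquad∎$$

### 4.2. A monotone quantity

Set
$$h=t/\kappa\le1,\qquad a=a_k,\qquad p=p_k/\kappa,\qquad Q=(V_k-E_0)/\kappa^2,$$
and put $f=f_k$ and $g=ha+g_k/\kappa$. Since $\varepsilon/\kappa^2=1-h^2$, system (5) becomes
$$ha'=p+hf,\qquad hp'=(Q-1)a+hg.\tag{9}$$

By (6) and (8), **the functions $a,p,f,g$ are bounded in $L^2(J)$.** For each $t$, the functions $a$ and $p$ belong to $H^1(J)$, so they are continuous on $\bar J$. The function $Q=E_0(L^{-2}-1)/\kappa^2$ is convex, vanishes on $M$, and tends to $+\infty$ at every other point as $t\to0$.

**Lemma 4.** *Suppose that $u\in\mathcal V_t$ and $x_0\in M$ are chosen, depending on $t$, so that $a(x_0)$ and $p(x_0)$ stay bounded. Then $\int_Ma^2\to1$.*

*Proof.* Let $b=\max M$. By Lemma 3 and symmetry, it suffices to assume $b<\beta$ and prove that $\int_b^{b+\delta/2}a^2\to0$.

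The $L^2$ bounds provide points $x_2\in(b+\delta/2,b+\delta)$ at which $a$ and $p$ stay bounded. Define
$$F=\frac{p^2+(1-Q)a^2}{1+Q}.$$
Then $|F|\le p^2+a^2$, so $F$ is bounded at $x_0$ and at $x_2$. From (9),
$$F'=-\frac{Q'\,(p^2+2a^2)}{(1+Q)^2}+\frac{2pg+2(1-Q)af}{1+Q}.$$
The last term is bounded in $L^1(J)$, and $Q'\ge0$ on $[x_0,x_2]$. Consequently
$$\sup_{[x_0,x_2]}F\le C,\qquad \int_{x_0}^{x_2}\frac{Q'a^2}{(1+Q)^2}\le C.$$

Define $w>0$ by $Q(b+w)=1/2$. Then $w\to0$. On $[b,b+w]$ we have $a^2\le3F\le C$. To the right of $b+w$, convexity gives $Q'\ge1/(2w)$. Thus, for every $\Lambda\ge1$,
$$\int_{[b,x_2]\cap\{Q\le\Lambda\}}a^2\le C(1+\Lambda)^2w.$$

Next, integrate the identity
$$h(ap)'=p^2+(Q-1)a^2+h(fp+ga)$$
over $[x_0,x_2]$. This gives $\int_{x_0}^{x_2}Qa^2\le C$. Altogether,
$$\int_b^{x_2}a^2\le C(1+\Lambda)^2w+C/\Lambda.$$
Let $t\to0$ and then $\Lambda\to\infty$. ∎

### 4.3. The Wronskian

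Let
$$\omega=a^{(1)}p^{(2)}-a^{(2)}p^{(1)}.$$
Then $\omega(x)$ is the determinant of the linear map $\mathcal V_t\to\mathbb R^2$ given by $u\mapsto(a(x),p(x))$. The square of the smaller singular value of this map is at most $|\omega(x)|$. Hence, for each $x$, some unit vector $u$ satisfies
$$a(x)^2+p(x)^2\le|\omega(x)|.\tag{10}$$

**Case 1: $M$ is a point.** By (9),
$$\omega'=f^{(1)}p^{(2)}-f^{(2)}p^{(1)}+a^{(1)}g^{(2)}-a^{(2)}g^{(1)}.$$
Both $\omega$ and $\omega'$ are bounded in $L^1(J)$, so $\omega$ is uniformly bounded on $\bar J$. By (10), we can choose $u$ satisfying the hypothesis of Lemma 4. Its conclusion is impossible, because $M$ has measure zero.

**Case 2: $M$ has positive length.** The $L^2$ bounds show that every choice of $u$ satisfies the hypothesis of Lemma 4 at suitable points $x_0$. Thus
$$\int_Ma^2\to1\quad\text{for every choice of }u.\tag{11}$$

On $M$ we have $Q=0$, and $B=c'\cdot\nabla_z$ is independent of $x$. Write $\phi=\phi_k$, $\psi=B\phi$ and $U=a\phi+U^\perp$. By Lemma 3, $U^\perp\to0$ in $L^2(M\times Y)$. By (4), $\nabla_zU^\perp$ is bounded there.

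It follows that $\langle BU^\perp,\theta\rangle\to0$ in $L^2(M)$ for every fixed $\theta\in L^2(Y)$. To see this, approximate $\theta$ by functions in $C_c^\infty(Y)$ and integrate by parts.

Put $\hat p=p+h\langle U,\psi\rangle$. Equations (3) and (9) give, with errors measured in $L^2(M)$,
$$a'=\hat p/h+\langle BU^\perp,\phi\rangle-\langle U^\perp,\psi\rangle=\hat p/h+o(1),$$
$$\hat p'=-a/h+ha+h\langle BU,\psi\rangle=-a/h+h(1+\|\psi\|^2)a+o(1).$$
Therefore
$$|(a^2+\hat p^2)'|\le C(a^2+\hat p^2)+r_t,\qquad \|r_t\|_{L^1(M)}\to0.\tag{12}$$

By (7) and (8),
$$\omega=\kappa^{-1}\big(\langle U^{(2)\perp},P^{(1)}\rangle-\langle U^{(1)\perp},P^{(2)}\rangle\big)\to0\quad\text{in }L^1(M).$$
Since $\hat p=p+h\langle\phi,\psi\rangle a+o(1)$ in $L^2(M)$, the determinant $\hat\omega$ of $u\mapsto(a,\hat p)$ also tends to zero in $L^1(M)$.

Choose $x_0\in M$, depending on $t$, with $\hat\omega(x_0)\to0$. As in (10), choose a unit vector $u$ with $a(x_0)^2+\hat p(x_0)^2\to0$. By (12) and Gronwall's inequality, $a\to0$ uniformly on $M$. This contradicts (11).

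## 5. Proof of Theorem B when $E_0=0$

By (4), this case can occur only for the Neumann condition. The zero eigenvalue is simple, so $E(t)>0$ and $\int_\Omega u=0$. We first show that $E=O(t^2)$.

Let $\sigma=|Y|L^n$ be the volume of the cross-section, and let a bar denote the mean over the cross-section. The Poincaré inequality on $Y$ gives
$$\int_I\sigma\bar u^2\ge1-CE.$$
Differentiating $\bar u=|Y|^{-1}\int_Yu(x,c+Lz)\,dz$ and using (2), we get
$$\bar u'=\overline{\partial_xu}+r,\qquad \int_I\sigma\tau^2r^2\le C\|\nabla_yu\|^2\le CE.$$

Put
$$\Phi(x)=\int_\alpha^x\sigma\bar u=-\int_x^\beta\sigma\bar u.$$
Testing the eigenvalue equation against functions $\eta\in C^1(\bar I)$ shows that $E\Phi=-t^2\sigma\,\overline{\partial_xu}$.

If $x$ lies in the right half of $I$ and $x'\ge x$, concavity gives $L(x')\le2L(x)$. Hence
$$|\Phi(x)|/\sqrt{\sigma(x)}\le C\int_x^\beta\sqrt\sigma\,|\bar u|.$$
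The symmetric estimate holds on the left half. Hardy's inequality now yields
$$\int_I\frac{\Phi^2}{\sigma\tau^2}\le C.$$

In particular $\Phi\bar u/\tau$ is integrable, so $\Phi\bar u$ tends to zero along a sequence approaching each endpoint. We may therefore integrate by parts:
$$1-CE\le\int_I\Phi'\bar u=\frac{t^2}E\int_I\sigma\big(\overline{\partial_xu}\big)^2-\int_I\Phi r\le\frac KE+C\sqrt E.$$
By (1), $tE'\ge2E(1-C\sqrt E)$. Lemma 2 gives $E=O(t^2)$.

It follows that $u^1,u^2$ are bounded in $H^1(\Omega)$ and that their $y$-gradients tend to zero. Along a subsequence, $E/t^2\to\lambda$, and $u^1,u^2$ converge weakly in $H^1$ and strongly in $L^2$ to orthonormal functions $v_1(x),v_2(x)$. Both limits solve
$$-(\sigma v')'=\lambda\sigma v\quad\text{on }I.$$
The integrated form of (7) passes to the limit and gives $\sigma(v_1v_2'-v_2v_1')=0$. Since $\sigma$ is continuous and positive on $I$, uniqueness for this ordinary differential equation makes $v_1$ and $v_2$ proportional. This is a contradiction.

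There is therefore no double branch. Lemma 1 completes the proofs of Theorems A and B. ∎

## 6. Proof of Theorem C

### Normalisation

Now $x\in\mathbb R^m$, with $m=d-1$, and $y\in\mathbb R$. After a similarity, the given diameter has endpoints $(0,0)$ and $(0,1)$. The domain lies in the unit balls centred at these two points. Hence
$$\Omega=\{(x,y):x\in D,\ b_-(x)<y<1-b_+(x)\},$$
where $D$ is convex and contains $0$. The functions $b_\pm$ are convex, are $C^{2,\gamma}$ near $0$, vanish at $0$, and satisfy $b_\pm\ge c_0|x|^2$.

Put $b=b_++b_-$ and $L=1-b$. After a linear change of $x$, we may assume
$$b=\tfrac12\sum_i\omega_i^2x_i^2+O(|x|^{2+\gamma}),\qquad x\cdot\nabla b=2b+O(|x|^{2+\gamma}),$$
where $\omega_1,\dots,\omega_m>0$ are linearly independent over $\mathbb Q$. By Lemma 1, it suffices to exclude a double branch of $q_t$. The main task is to prove that $\varepsilon=O(t)$.

Fix a small ball $D_0$ about $0$ on whose closure $b_\pm$ are $C^{2,\gamma}$ and $L\ge1/2$.

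### Step 1: a Rellich inequality

By convexity, $x\cdot\nabla b_\pm\ge b_\pm$. For small $\delta>0$, the functions
$$\psi_\pm=\min(x\cdot\nabla b_\pm,\delta)$$
therefore equal $\delta$ outside a compact subset of $D_0$. They are Lipschitz, are comparable to $|x|^2$ on $D$, and satisfy $|\nabla\psi_\pm|\le C|x|$. Put $\psi=\psi_++\psi_-$ and
$$Z=(x,\zeta),\qquad \zeta=(1-y)\psi_--y\psi_+.$$

The outward normal $\mathbf n$ is a positive multiple of $(\nabla b_\pm,\pm1)$ on the two graphs. On the rest of the boundary it is almost everywhere a horizontal outward normal of $D$. Since $0\le y\le1$, we have $Z\cdot\mathbf n\ge0$ almost everywhere.

Let $G=\operatorname{diag}(t^2I_m,1)$ and $e=G\nabla u\cdot\nabla u$. Dirichlet eigenfunctions of a convex domain lie in $H^2$ [G, Theorem 3.2.1.2]. We may thus apply the divergence theorem to $2(Z\cdot\nabla u)G\nabla u-(e-E|u|^2)Z$. This gives Rellich's identity
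$$\int_\Omega\Big[2\sum_{i,l}(G\nabla u)_i\,\partial_iZ_l\,\partial_lu-(e-E|u|^2)\operatorname{div}Z\Big]=\int_{\partial\Omega}e\,Z\cdot\mathbf n\ge0.$$
For Lipschitz $\eta(x)$, testing the eigenvalue equation against $\eta u$ gives
$$\int_\Omega\eta\,(e-E|u|^2)=-t^2\int_\Omega u\,\nabla\eta\cdot\nabla_xu.\tag{13}$$

Write $X=\int_\Omega\psi\,u_y^2$. Since $\zeta_y=-\psi$ and $\operatorname{div}Z=m-\psi$, these two identities imply
$$2X\le2K+t^2\int_\Omega\nabla_xu\cdot(2u_y\nabla_x\zeta-u\nabla\psi)\le2K+Ct\sqrt{KX}.$$
The last step uses $\int|u|^2dy\le\int u_y^2\,dy$ on each vertical chord. For small $t$ we conclude that
$$X\le(1+Ct)K,\qquad \int_\Omega|x|^2(|u|^2+u_y^2)\le CK.\tag{14}$$

It follows that $m=-2\int u\,x\cdot\nabla_xu\le CK/t$. Integrating (1) then gives
$$\varepsilon\ge c_1t\tag{15}$$
for some $c_1>0$. The set $\mathcal T=\{t:K\le\varepsilon\}$ accumulates at $0$, since otherwise (1) would give $\varepsilon=O(t^2)$.

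### Step 2: the bound $\varepsilon=O(t)$

Over $D_0$, define $a_j,p_j,f_j,g_j$ as in Section 3, with $Y=(0,1)$, $c=b_-$ and $\mu_j=\pi^2j^2$. The quantities $p_j$ and $f_j$ are now vectors. The derivation of (5) gives
$$t\nabla a_j=p_j+tf_j,\qquad t\operatorname{div}p_j=(V_j-E)a_j+tg_j.\tag{16}$$
The coefficients of $B$ are $O(|x|)$. By (14), each of $p_j$, $f_j$, $g_j/|x|$ and $|x|a_j$ has $L^2(D_0)$ norm at most $C_j\sqrt K$.

For $\eta\in C_c^\infty(D_0)$ with $\nabla\eta(0)=0$, multiplying the second equation of (16) by $\eta a_j$ therefore gives
$$\int\eta\,\big(|p_j|^2+(V_j-E)a_j^2\big)=O(tK).\tag{17}$$

Fix $\chi\in C_c^\infty(D_0)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Let $t\in\mathcal T$ be small.

By (17), $\int\chi^2(V_j-E)a_j^2=O(K)$ for each fixed $j$. Since $V_j-\mu_j=O(|x|^2)$, we obtain $\|\chi a_j\|^2=O(K)$ whenever $\mu_j<E_0$.

By (13) with $\eta=\chi^2$, we also have $\sum_j\int\chi^2(V_j-E)a_j^2=O(K)$. Subtract the finitely many terms with $\mu_j\le E_0$. In the remaining terms, $V_j-E$ has a uniform positive lower bound, so $\sum_{\mu_j>E_0}\|\chi a_j\|^2=O(K)$.

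On the other hand, $\|\chi u\|^2=1-O(K)$ by (14). Hence $E_0=\mu_k$ for some $k$, and $a=a_k$ satisfies
$$\|\chi a\|^2=1-O(K).\tag{18}$$

Put $W=V_k-\mu_k$, which is comparable to $|x|^2$ on $D_0$. Taking $\eta=\chi^2|x|^2$ in (17) and using (15), we get
$$\int\chi^2|x|^4a^2\le C(\varepsilon K+tK)\le C\varepsilon^2.$$
Together with $\int\chi^2|x|^2a^2\le C\varepsilon$, Hölder's inequality gives $\int\chi^2|x|^{2+\gamma}a^2\le C\varepsilon^{1+\gamma/2}$.

Moreover, on $D_0$,
$$W=(1-L^2)V_k\le(\psi+C|x|^{2+\gamma})V_k,\qquad V_ka^2\le\int u_y^2\,dy.$$
Now (17) with $\eta=\chi^2$ yields
$$\varepsilon\|\chi a\|^2\le K+X+C\varepsilon^{1+\gamma/2}.$$
By (14), (15) and (18),
$$t\varepsilon'=2K\ge\varepsilon\,(1-C\varepsilon^{\gamma/2}).$$
This inequality holds trivially for $t\notin\mathcal T$. Lemma 2 therefore gives $\varepsilon=O(t)$.

### Step 3: the limiting oscillator

Let $t\to0$ in $\mathcal T$ along a sequence with $\varepsilon/t\to\lambda$. Then $K=O(t)$. Define
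$$A(\xi)=t^{m/4}(\chi a)(\sqrt t\,\xi).$$
By (14) and (16), both $\nabla A$ and $|\xi|A$ are bounded in $L^2(\mathbb R^m)$. The functions $A$ are therefore precompact in $L^2$.

By (18), the linear map $u\mapsto A$ is asymptotically isometric on $\mathcal V_t$. Along a subsequence, the images of $u^1,u^2$ thus converge to an orthonormal pair $A_1,A_2\in H^1(\mathbb R^m)$ with $|\xi|A_i\in L^2$.

System (16) gives
$$-t\Delta_xa+t^{-1}(W-\varepsilon)a=-t\operatorname{div}_xf_k-g_k.$$
After rescaling, the right side tends to zero in distributions, because $f_k,g_k\to0$ in $L^2$. Hence $A_1$ and $A_2$ are eigenfunctions, with the same eigenvalue $\lambda$, of
$$-\Delta_\xi+\mu_k\sum_i\omega_i^2\xi_i^2.$$
The eigenvalues of this oscillator are $\sqrt{\mu_k}\sum_i(2n_i+1)\omega_i$, with $n_i\in\mathbb Z_{\ge0}$. They are simple because the $\omega_i$ are rationally independent. This contradiction proves Theorem C. ∎

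## 7. Proof of Theorem D

Let $\Pi$ be a convex $d$-polytope. By the Corollary, or by [HJ2], there is a $d$-simplex $\Sigma$ with simple Dirichlet spectrum. We use the classical projective degeneration of a polytope to a simplex along a flag of faces.

Place $\Pi$ in $\{1\}\times\mathbb R^d\subset\mathbb R^{d+1}$. Choose faces $F_0\subset\dots\subset F_d=\Pi$ with $\dim F_j=j$, and vertices $e_j\in F_j\setminus F_{j-1}$, where $F_{-1}=\emptyset$. The $e_j$ form a basis of $\mathbb R^{d+1}$. In this basis, each vertex $v\in F_j\setminus F_{j-1}$ has coordinates $(v_0,\dots,v_j,0,\dots,0)$ with $v_j>0$.

For $0<s\le s_0$, with $s_0$ small, the map
$$T_s(v)=\frac{\sum_is^{-i}v_ie_i}{\sum_is^{-i}v_i}$$
is therefore admissible. It fixes every $e_j$. For each vertex $v\in F_j\setminus F_{j-1}$, the path $T_s(v)$ extends analytically to $s=0$ with value $e_j$.

Identify $\operatorname{conv}(e_0,\dots,e_d)$ affinely with $\Sigma$. We obtain projective images $\Pi_s\supset\Sigma$ such that, with $\Pi_0=\Sigma$, the path $s\mapsto\Pi_s$ is Lipschitz on $[0,s_0]$ in the Hausdorff metric.

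Put the origin in the interior of $\Sigma$. Then $\Pi_s\subset(1+C|s-s'|)\Pi_{s'}$. Domain monotonicity and scaling give, for the ordered Dirichlet eigenvalues,
$$|\log\lambda_j(\Pi_s)-\log\lambda_j(\Pi_{s'})|\le C|s-s'|,\tag{19}$$
with $C$ independent of $j$.

Near any $s>0$, an analytic branch $E$ takes its values among finitely many of the ordered eigenvalues. Thus (19) implies $|(\log E)'|\le C$, and every branch is bounded as $s\to0$.

A double branch would then give $\lambda_j(\Pi_s)=\lambda_{j+1}(\Pi_s)\le C$ for some $j=j(s)$. By (19), $j(s)$ is bounded. Letting $s\to0$ along a sequence with constant $j$ produces a multiple eigenvalue of $\Sigma$, a contradiction. Lemma 1 proves the first assertion.

For the second assertion, let $\mathcal B$ be the Borel set of affinely spanning $N$-tuples whose convex hull has a multiple eigenvalue. Let $O$ be a small neighbourhood of a spanning tuple $v^0$. All projective maps near the identity are admissible for every tuple in $O$. By the first assertion and Fubini's theorem, the set $\{v\in O:Tv\in\mathcal B\}$ is null for almost every such $T$. Hence $\mathcal B\cap T(O)$ is null. We may choose $T$ so close to the identity that $v^0\in T(O)$. Thus $\mathcal B$ is locally null, and therefore null. ∎
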